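\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\EE}{\mathbf E}
\newcommand{\oH}{\overline H}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Time-dependent Hamilton-Jacobi equations in 1d]{Random homogenization of time-dependent non-convex Hamilton-Jacobi equations in 1d}
\author{Claude}
\date{Autonomous unpublished manuscript}

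\begin{document}

\begin{abstract}
We prove almost sure homogenization of superlinear non-convex Hamilton-Jacobi equations in one space dimension when the medium is stationary ergodic in space and time. A degenerate quasilinear viscous term is allowed, and no mixing is assumed. Superlinearity cannot be weakened to coercivity. For media that do not depend on time, we show that coercivity is enough. This extends homogenization theorems of Gao, of Kosygina and Yilmaz, of Davini and of Jin.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Write $z=(x,t)$. This paper concerns the limit $\epsilon\to0$ in the equation
\begin{equation}\label{eq:eps}
\begin{cases}
u^\epsilon_t+H(u^\epsilon_x,\frac z\epsilon,\omega)=\epsilon\,a(u^\epsilon_x,\frac z\epsilon,\omega)\,u^\epsilon_{xx} & z\in\RR\times(0,+\infty),\\
u^\epsilon(x,0)=g(x) & x\in\RR,
\end{cases}
\end{equation}
where $H$ and $a\geq0$ are stationary ergodic in $z$. The first order case $a\equiv0$ is included. We say that \eqref{eq:eps} \emph{homogenizes} if there is a deterministic $\oH\in C(\RR)$ such that, for a.e.\ $\omega$ and every $g\in UC(\RR)$, $u^\epsilon$ converges locally uniformly on $\RR\times[0,+\infty)$ to the solution of
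\begin{equation}\label{eq:eff}
\begin{cases}
\overline u_t+\oH(\overline u_x)=0 & z\in\RR\times(0,+\infty),\\
\overline u(x,0)=g(x) & x\in\RR.
\end{cases}
\end{equation}

For convex first order equations, random homogenization goes back to Souganidis \cite{Sou} and Rezakhanlou-Tarver \cite{RT}. Convex equations in space-time ergodic media were treated by Kosygina-Varadhan \cite{KV}, Schwab \cite{Sch} and Jing-Souganidis-Tran \cite{JST}. Without convexity, homogenization can fail in two or more space dimensions, as shown by Ziliotto \cite{Zi} and Feldman-Souganidis \cite{FS}. The examples in \cite{FS} include superlinear Hamiltonians.

In one space dimension, much is known for media that do not depend on time. For $a\equiv0$, Armstrong-Tran-Yu \cite{ATY} treated $H(p)+V(x,\omega)$, and Gao \cite{Gao} treated every coercive $H(p,x,\omega)$. For $a=a(x,\omega)>0$, general non-convex Hamiltonians were treated independently by Davini \cite{Da} and Kosygina-Yilmaz \cite{KY}. Very recently, Jin \cite{Jin} deduced from their results the degenerate case $a(x,\omega)\geq0$, for Hamiltonians that grow like $|p|^\gamma$, $\gamma>1$, and satisfy the matching Lipschitz bounds.

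Our purpose is to remove the assumption that the medium is constant in time. To our knowledge, homogenization in general space-time ergodic media was not known even for $a\equiv0$ and $H=(p^2-1)^2+V(x,t,\omega)$.

\subsection{Assumptions and main results}

Let $a=\sigma^2$. The functions $H(p,z,\omega)$ and $\sigma(p,z,\omega)$ are continuous in $(p,z)\in\RR\times\RR^2$ and measurable on a probability space $(\Omega,\mathcal F,\PP)$.

\medskip
\textbf{(A1)} Stationary Ergodic: an ergodic group $\{\tau_z\}_{z\in\RR^2}$ of measure-preserving maps acts on $\Omega$, and $(H,\sigma)(p,z,\tau_{z'}\omega)=(H,\sigma)(p,z+z',\omega)$.

\medskip
\textbf{(A2)} Superlinear: $\inf_{z,\omega}H(p,z,\omega)/|p|\to+\infty$ as $|p|\to+\infty$.

\medskip
\textbf{(A3)} Locally Uniformly Continuous: for each compact $K\subset\RR$, $H$ and $\sigma$ are bounded and uniformly continuous on $K\times\RR^2$, uniformly in $\omega$.

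\medskip
\textbf{(A4)} Diffusion: there is $\Lambda\geq0$ with $0\leq\sigma\leq\Lambda$ and $|\sigma(p,z,\omega)-\sigma(p,z',\omega)|\leq\Lambda|z-z'|$.

\medskip
\textbf{(A5)} Structure: for each $\eta>0$ there is $C_\eta$ such that, whenever $|z-z'|\leq1$,
\[
|H(p,z,\omega)-H(p,z',\omega)|\leq\eta+C_\eta|z-z'|\,(1+|H(p,z,\omega)|).
\]

Solutions are viscosity solutions \cite{CIL}. A solution (sub-solution, super-solution) on a half-plane $\RR\times[s,+\infty)$ is always required to be continuous (upper, lower semicontinuous) up to $t=s$, and to be $O(1+|x|)$ on bounded time intervals.

\begin{theorem}\label{thm:main}
Assume \textbf{(A1)-(A5)}. Then \eqref{eq:eps} has a unique solution for every $\epsilon\in(0,1]$, $\omega\in\Omega$ and $g\in UC(\RR)$, and it homogenizes. Moreover,
\begin{equation}\label{eq:Hbounds}
\inf_{z,\omega}H(p,z,\omega)\leq\oH(p)\leq\sup_{z,\omega}H(p,z,\omega).
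\end{equation}
\end{theorem}

Condition \textbf{(A5)} provides a comparison principle. It holds for
\[
H=c(z,\omega)G(p)+b(z,\omega)p+V(z,\omega),
\]
where $G$ is any continuous superlinear function, $b$ and $c$ are bounded and Lipschitz, $\inf c>0$, and $V$ is bounded and uniformly continuous, all uniformly in $\omega$. It also holds if $H\geq|p|^\gamma/C-C$ and $|D_zH|\leq C(1+|p|^\gamma)$. We do not claim that it is necessary.

The next two theorems describe what happens when \textbf{(A2)} is replaced by

\medskip
\textbf{(A2$'$)} Coercive: $\inf_{z,\omega}H(p,z,\omega)\to+\infty$ as $|p|\to+\infty$.

\begin{theorem}\label{thm:static}
If $H$ and $a$ do not depend on $t$, the conclusions of Theorem \ref{thm:main} hold under \textbf{(A1)}, \textbf{(A2$'$)}, \textbf{(A3)} and \textbf{(A4)} alone.
\end{theorem}

For $a\equiv0$ this is the main theorem of \cite{Gao}. It also contains the homogenization statements of \cite{Da,KY,Jin}. It needs no positivity of $a$, no growth rate or Lipschitz continuity of $H$, and no a priori hypothesis on solutions. In addition, $a$ may depend on the gradient.

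\begin{theorem}\label{thm:counter}
There is a stationary ergodic field $c(z,\omega)\in[1,2]$, $3$-Lipschitz in $z$, with the following property. Let $H=c(z,\omega)|p|$ and $a\equiv0$. For a.e.\ $\omega$ and every nondecreasing $g\in UC(\RR)$, $u^\epsilon$ converges to $g(x-t)$ along one deterministic sequence $\epsilon\to0$, and to $g(x-2t)$ along another.
\end{theorem}

This Hamiltonian satisfies \textbf{(A1)}, \textbf{(A2$'$)} and \textbf{(A3)-(A5)}. So Theorem \ref{thm:main} is false with coercivity in place of superlinearity, and by \cite{FS} it is false in higher dimensions. The phenomenon behind Theorem \ref{thm:counter} is known: Chaika-Krishnan \cite{CK} and Bakhtin-Li \cite{BL} constructed ergodic planar fields whose trajectories have no asymptotic direction. We include a short variant that has the uniform bounds required here.

\subsection{Main difficulty and main idea}

When the medium does not depend on time, the cell problem is an ordinary differential equation. The proofs in \cite{ATY,Gao} select and glue branches of $H(p,x,\omega)=\mu$, and the proof in \cite{KY} studies a first order equation for the derivative of the corrector. These tools are lost when $H$ depends on $t$. So are the usual Lipschitz estimates, which come from invariance under time shifts.

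We use instead that, in one dimension, the evolution preserves the relation $u_x\leq v_x$. The proof has three parts.

First, superlinearity gives an integral bound on the gradient, a weak form of the equation and equicontinuity (Section \ref{sec:aux}). These replace the Lipschitz estimate.

Secondly, on an ergodic extension of the probability space we construct a \emph{maximal} family of space-time correctors with ordered gradients (Sections \ref{sec:corr} and \ref{sec:chain}). The correctors define $\oH$ on a closed set $\mathcal E$ of slopes, and we interpolate linearly on the gaps of $\mathcal E$.

Thirdly, we take a solution whose gradient crosses that of each corrector at most once, and we look at it from a random point of a large box. In the limit we see correctors again, and by maximality their slopes lie in $\mathcal E$. This forces the effective equation to hold almost everywhere. Solutions of this kind provide enough test functions (Section \ref{sec:hom}).

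Several ideas come from earlier work. A flux defined on a closed set of densities and interpolated linearly is used for attractive particle systems by Bahadoran-Guiol-Ravishankar-Saada \cite{BGRS1,BGRS2}; see also Rezakhanlou \cite{Re}. A closed set of corrector slopes, with constant interpolation, is the basis of \cite{KY}. Correctors are obtained as limits in law by Cardaliaguet-Souganidis \cite{CS}. The crossing argument is the classical one for lap numbers \cite{Ma}, and the last step is a form of the perturbed test function method of Evans \cite{Ev}.

\section{Preliminaries}

Until the end of Section \ref{sec:hom} we assume \textbf{(A1)-(A5)}. We identify $\omega$ with its pair $(H,\sigma)$ and replace $\Omega$ by the closure of the set of these pairs under locally uniform convergence. Then $\Omega$ is a compact metric space, the shifts act continuously, and \textbf{(A1)-(A5)} still hold.

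After adding a constant to $H$, there is a convex nondecreasing superlinear function $\alpha$ with $H(p,z,\omega)\geq\alpha(|p|)\geq1$. With a new $C_\eta$, \textbf{(A5)} gives
\begin{equation}\label{eq:A5}
H(p,z',\omega)\leq\eta+(1+C_\eta|z-z'|)H(p,z,\omega),\qquad|z-z'|\leq1.
\end{equation}
Unless we say otherwise, ``solution'' refers to the unscaled equation
\begin{equation}\label{eq:HJ}
u_t+H(u_x,z,\omega)=a(u_x,z,\omega)u_{xx}.
\end{equation}
If $u$ solves it, then $\epsilon u(z/\epsilon)$ solves the equation in \eqref{eq:eps}. We often omit $\omega$. Rectangles have sides parallel to the axes and nonempty interior.

\subsection{Barriers}

Denote $\beta(k):=\sup\{H(p,z,\omega):|p|\leq k+1\}+\Lambda^2(k+1)$.

\begin{lemma}\label{lem:barrier}
Let $f\in C^2(\RR)$ with $|f'|,|f''|\leq k$. If $u$ is a sub-solution on $\RR\times[s,+\infty)$ and $u(\cdot,s)\leq f$, then $u\leq f+\beta(k)(t-s)$. If $u$ is a super-solution and $u(\cdot,s)\geq f$, then $u\geq f-\beta(k)(t-s)$.
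\end{lemma}

\begin{proof}
Fix $\bar t>s$, and $b$ such that $|u-f|\leq(b-1)(1+|x|)$ for $t\leq\bar t$. Let $\zeta\in C^2(\RR)$ vanish on $(-\infty,0]$, with $0\leq\zeta''\leq1$ and $\zeta'=b$ near $+\infty$. Let $V:=\sup_{|p|\leq k+b}H$ and $R>V(\bar t-s)$. Define
\[
\phi^\pm:=f\pm\big[\beta(k)(t-s)+\zeta(|x|+V(t-s)-R)\big].
\]
Since $H\geq0$, $\phi^+$ is a classical super-solution for $t\leq\bar t$. Also $\phi^-$ is a classical sub-solution: where $\zeta'\leq1$ this follows from the definition of $\beta$, and elsewhere from $H\leq V\leq V\zeta'$. For large $|x|$ we have $\phi^-\leq u\leq\phi^+$. Compare $u$ with these smooth functions on a large rectangle, and let $R\to\infty$.
\end{proof}

We record two consequences for a solution $u$. Taking $f=c\pm(M+k\sqrt{1+(x-x_0)^2})$, we see that if $|u(x,s)-c|\leq M+k|x-x_0|$ for all $x$, then
\begin{equation}\label{eq:B1}
|u(x,t)-c|\leq M+k+k|x-x_0|+\beta(k)(t-s),\qquad t\geq s.
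\end{equation}
If $u(x,s)=f(x)+o(|x|)$ with $f$ as in the lemma, then for each $\delta\in(0,1)$ there is $C_\delta$ with
\begin{equation}\label{eq:B2}
|u(x,t)-f(x)|\leq C_\delta+\delta|x|+\beta(k+1)(t-s),\qquad t\geq s.
\end{equation}
In particular, the slopes of $u(\cdot,t)$ at $\pm\infty$ are preserved.

\subsection{Comparison Principle}

\begin{lemma}\label{lem:CP}
Let $u$ be a sub-solution and $v$ a super-solution.

$(1)$ Let $O\subset\{t<\bar t\,\}$ be bounded and open, and let $u$, $-v$ be bounded and upper semicontinuous on $\overline O$. If $u\leq v$ on $\partial O\cap\{t<\bar t\,\}$, then $u\leq v$ in $O$.

$(2)$ If $u,v$ are defined on $\RR\times[0,+\infty)$ and $u(\cdot,0)\leq g\leq v(\cdot,0)$ with $g\in UC(\RR)$, then $u\leq v$.
\end{lemma}

\begin{proof}
(1) Suppose not. Subtract from $u$ a small multiple of $1/(\bar t-t)$. Then $u$ is a strict sub-solution with some margin $2\eta>0$, and still $\sup(u-v)>0$. Let $(z,z')$ maximize
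\[
\Phi_\delta:=u(z)-v(z')-|z-z'|^2/(2\delta).
\]
By \cite[Lemma 3.1]{CIL}, $|z-z'|^2/\delta\to0$ as $\delta\to0$, and $z,z'\in O$ for small $\delta$. Put $(p,b):=(z-z')/\delta$. By the theorem on sums \cite[Theorem 3.2]{CIL} there are $X,Y\in[-3/\delta,3/\delta]$ such that $X\xi^2-Y\xi'^2\leq3(\xi-\xi')^2/\delta$ for all $\xi,\xi'\in\RR$, and
\[
2\eta+b+H(p,z)\leq a(p,z)X,\qquad b+H(p,z')\geq a(p,z')Y.
\]
Multiply the first inequality by $1+\kappa$, where $\kappa:=C_\eta|z-z'|$, and subtract the second. By \eqref{eq:A5} and \textbf{(A4)},
\[
\eta\leq\kappa|b|+\frac3\delta\big(\sqrt{1+\kappa}\,\sigma(p,z)-\sigma(p,z')\big)^2\leq C\frac{|z-z'|^2}\delta.
\]
This is false for small $\delta$.

(2) Apply Lemma \ref{lem:barrier} to mollifications of $g$. This gives a nondecreasing $m$ with $m(0^+)=0$ and
\begin{equation}\label{eq:init}
u\leq g+m(t),\qquad v\geq g-m(t).
\end{equation}
So $u(z)-v(z')\leq C(1+|x-x'|)$ for bounded times. Argue as in (1) on $\{t<\bar t,\ t'\leq\bar t+1\}$. The number $M_\delta:=\sup\Phi_\delta$ is finite and decreases to a positive limit as $\delta\downarrow0$. At a maximum point of $\Phi_\delta-\theta\sqrt{1+x^2}$ we have
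\[
\limsup_{\theta\to0}|z-z'|^2/(4\delta)\leq M_{2\delta}-M_\delta,
\]
and the right side tends to $0$ with $\delta$. By \eqref{eq:init}, $t,t'>0$ when $\delta$ and then $\theta$ are small. For fixed $\delta$ the numbers $p,X,Y$ are bounded. So by \textbf{(A3)} the extra terms vanish as $\theta\to0$, and we reach the same contradiction.
\end{proof}

By Perron's method \cite[Section 4]{CIL}, with the barriers of Lemma \ref{lem:barrier}, problem \eqref{eq:eps} has a unique solution. Rescaling does not increase the bounds on $f'$ and $f''$ when $\epsilon\leq1$. Hence $|u^\epsilon-g|\leq m(t)$ with $m$ independent of $\epsilon$.

\begin{remark}\label{rem:component}
Let $u$ be a continuous sub-solution and $v$ a continuous super-solution on a closed rectangle. Then every connected component of $\{u>v\}$ meets the bottom or a lateral side. Otherwise Lemma \ref{lem:CP}(1) would apply to that component with the top side removed.
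\end{remark}

\section{Auxiliary Lemmas in a Fixed Environment}\label{sec:aux}

\subsection{Estimation of Gradient}

Denote
\[
A(p,z):=\int_0^pa(r,z)\,dr,\qquad B(p,z):=\partial_xA(p,z).
\]
By \textbf{(A4)}, $A(p,\cdot)-A(p',\cdot)$ is $2\Lambda^2|p-p'|$-Lipschitz. So for a.e.\ $z$, $B(p,z)$ exists for all $p$, is $2\Lambda^2$-Lipschitz in $p$, and vanishes at $p=0$.

\begin{lemma}\label{lem:weak}
Let $u$ be a solution in an open set $O$.

$(1)$ The functions $u_x$ and $H(u_x,z)$ belong to $L^1_{loc}(O)$, and for all $\phi\in C_c^\infty(O)$,
\[
W(u,\phi):=\int\big[-u\phi_t+A(u_x,z)\phi_x+\big(B(u_x,z)+H(u_x,z)\big)\phi\big]dz=0.
\]

$(2)$ If $|u|\leq MT$ on $z_0+[-2T,2T]^2\subset O$, then $\int_{z_0+[-T,T]^2}\alpha(|u_x|)\,dz\leq CT^2$. Here $C$ depends only on $M$, $\min\{T,1\}$ and the bounds in \textbf{(A2)-(A4)}.
\end{lemma}

\begin{proof}
STEP 1: Sup-convolution. Let $u$ be any continuous sub-solution on a closed rectangle $Q$. Define
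\[
u^\delta(z):=\max_{z'\in Q}\Big\{u(z')-\frac{(x-x')^2}{2\delta}-\frac{(t-t')^2}{2\delta'}\Big\},
\]
and let $z'$ denote a maximizer. We take $\delta'\leq\delta$ so small that always $\sup_\xi|u(\xi,t')-u(\xi,t)|\leq\delta^2$. As $\delta\to0$, $u^\delta\to u$ and $|z-z'|^2/\delta\to0$ uniformly.

The function $u^\delta$ is semiconvex, so it is twice differentiable at a.e.\ $z$. Take such a point with $z'$ interior, and put $p:=u^\delta_x=(x'-x)/\delta$ and $Y:=u^\delta_{xx}\geq-1/\delta$. For each $\lambda\in\RR$,
\[
u(x'+h,t'+l)\leq u^\delta(x+\lambda h,t+l)+\frac{(x'-x+(1-\lambda)h)^2}{2\delta}+\frac{(t-t')^2}{2\delta'},
\]
with equality at $h=l=0$. Therefore
\[
u^\delta_t+H(p,z')\leq a(p,z')\big(\lambda^2Y+(1-\lambda)^2/\delta\big).
\]
If $\sigma(p,z')>0$, take $\lambda=\sigma(p,z)/\sigma(p,z')$. If $\sigma(p,z')=0$, use $Y\geq-1/\delta$. In both cases
\begin{equation}\label{eq:pointwise}
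u^\delta_t+H(p,z')\leq a(p,z)Y+\Lambda^2|z-z'|^2/\delta.
\end{equation}
The function $x\mapsto A(u^\delta_x,x,t)$ becomes nondecreasing after adding a large multiple of $x$. So its distributional derivative is at least its a.e.\ derivative $a(p,z)Y+B(p,z)$. For $\phi\geq0$ supported in the interior of $Q$ we get, as $\delta\to0$,
\begin{equation}\label{eq:approx}
\int\big[-u^\delta\phi_t+A(u^\delta_x,z)\phi_x+\big(B(u^\delta_x,z)+H(u^\delta_x,z')\big)\phi\big]dz\leq o(1).
\end{equation}

STEP 2: Proof of (2). Let $z_0=0$. Take $\chi\in C^2(\RR)$ with $\chi=-M-2$ for $|x|\leq\frac54$ and $\chi=M+2$ for $|x|\geq\frac32$. For some $C_0\geq1$ and any $|t_0|\leq T$, the function $T\chi(x/T)-C_0(t-t_0)$ is a classical sub-solution. Let $\hat u$ be its maximum with $u$ on $\{|x|\leq2T,\ |t-t_0|\leq T/C_0\}$. Then $\hat u$ is a sub-solution, equals $u$ for $|x|\leq\frac54T$, and does not depend on $x$ for $|x|\geq\frac32T$.

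Apply \eqref{eq:approx} to $\hat u$ and $\phi=\phi_1(x/T)\phi_2(C_0(t-t_0)/T)$. Here $\phi_1$ and $\phi_2$ are cutoffs supported in $(-2,2)$ and $(-1,1)$, and equal to $1$ on $[-\frac74,\frac74]$ and $[-\frac12,\frac12]$. The term with $A$ vanishes for small $\delta$, because $\hat u^\delta_x=0$ on the support of $\phi_x$. Since $|B(p,z)|\leq\frac12\alpha(|p|)+C$, we obtain
\[
\int\phi\,\alpha(|\hat u^\delta_x|)\,dz\leq CT^2+o(1).
\]
So the $\hat u^\delta_x$ are uniformly integrable on $\{|x|\leq T,\ |t-t_0|\leq T/(2C_0)\}$. On this set $u_x\in L^1$, and $\int\alpha(|u_x|)\leq CT^2$ by weak lower semicontinuity. Summing over a bounded number of $t_0$ proves (2).

\medskip
STEP 3: $W\leq0$. Statement (1) is local, so we may assume that $\phi\geq0$ is supported near the center of a small square as in Step 2. There $\hat u=u$, and we write $u^\delta$ for $\hat u^\delta$. For a.e.\ $z$, $u(\cdot,t)$ has a derivative $p$ at $x$. Comparing the maximizer $z'$ with the competitor $(x+\delta p,t)$ gives
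\[
(u^\delta_x-p)^2\leq o(1)(1+|u^\delta_x|).
\]
Hence $u^\delta_x\to u_x$ a.e.\ along any sequence $\delta\to0$, and in $L^1$ by uniform integrability. By \eqref{eq:approx} and Fatou's lemma, $\phi H(u_x,z)$ is integrable and $W(u,\phi)\leq0$.

\medskip
STEP 4: $W\geq0$. Here Fatou's lemma goes the wrong way, so we first truncate the gradient. Let $Q=I\times J\subset O$ be a closed rectangle of diameter at most $1$ whose interior contains the support of $\phi$. Fix $z_0\in Q$ and put $G:=H(\cdot,z_0)$. By \eqref{eq:A5}, $G/C\leq H(\cdot,z)\leq CG$ for $z\in Q$. In particular $G(u_x)\in L^1(Q)$.

For large $n$, let $k_\pm$ minimize $G(p)\mp np$. Then $k_\pm\to\pm\infty$ as $n\to\infty$, and
\begin{equation}\label{eq:support}
G(p)\geq G(k_\pm)\pm n(p-k_\pm),\qquad p\in\RR.
\end{equation}
For $\delta\geq0$ let $\psi_\delta(h):=\max_{k_-\leq p\leq k_+}(ph-\delta p^2/2)$. On $\RR\times J$ define
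\[
\underline u(z):=\min_{x'\in I}\{u(x',t)+\psi_0(x-x')\},\qquad
u_\delta(z):=\min_{z'\in Q}\Big\{u(z')+\psi_\delta(x-x')+\frac{(t-t')^2}{2\delta'}\Big\}.
\]
Both have $x$-slopes in $[k_-,k_+]$. Since $\psi_\delta$ is the inf-convolution of $\psi_0$ and $h^2/(2\delta)$, $u_\delta$ is the usual inf-convolution of $\underline u$. As in Step 3, $u_\delta\to\underline u$ uniformly and $\partial_xu_\delta\to\underline u_x$ a.e. For $n$ large and $\delta$ small, the minimizer $z'$ is interior whenever $z$ is in the support of $\phi$.

At a point where $u_\delta$ is twice differentiable, let $p$ and $Y$ be its first two $x$-derivatives. We claim that
\[
\partial_tu_\delta+H(p,z')\geq a(p,z)Y-o(1).
\]
If $k_-<p<k_+$, then $x-x'=\delta p$ and $\psi_\delta(h)=h^2/(2\delta)$ near $x-x'$, so the proof of \eqref{eq:pointwise} applies with the signs reversed. If $p=k_\pm$, then $Y=0$, and the choice $\lambda=1$ gives the claim. Thus $u_\delta$ satisfies the reverse of \eqref{eq:approx}.

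Let $F_n:=\{z\in Q:\underline u_x\in\{k_-,k_+\}\}$. At a.e.\ point outside $F_n$ we have $z'\to z$. Letting $\delta\to0$ gives
\begin{equation}\label{eq:trunc}
W(\underline u,\phi)\geq-C\int_{F_n}G(\underline u_x)\,dz.
\end{equation}

Fix $t$ such that $u(\cdot,t)$ is absolutely continuous on $I$. A minimizer $x'$ in the definition of $\underline u(x,t)$ belongs to the contact set $\{\underline u=u\}$, and $\underline u$ is affine between $x'$ and $x$. So each component of $\{\underline u<u\}$ splits into at most two intervals. One starts at a contact point and has $\underline u_x=k_+$, so $\int(u_x-k_+)\geq0$ over it. The other ends at a contact point and has $\underline u_x=k_-$, so $\int(u_x-k_-)\leq0$ over it. On the contact set, $\underline u_x=u_x$ a.e. Hence $\underline u_x=u_x$ a.e.\ in $Q\setminus F_n$, and by \eqref{eq:support},
\[
\int_{F_n}G(\underline u_x)\,dz\leq\int_{F_n}G(u_x)\,dz.
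\]
The right side is bounded and $G(k_\pm)\to\infty$, so $|F_n|\to0$. Then both sides tend to $0$. Since also $\underline u\to u$ uniformly on $Q$, we get $W(\underline u,\phi)\to W(u,\phi)$, and \eqref{eq:trunc} gives $W(u,\phi)\geq0$.
\end{proof}

\begin{corollary}\label{cor:rigid}
If $u,v$ are solutions on $\RR^2$ for the same $\omega$, and $u-v$ does not depend on $x$, then $u-v$ is constant.
\end{corollary}

\begin{proof}
Subtracting the two weak forms gives $(u-v)_t=0$.
\end{proof}

\subsection{Crossing Lemma}

\begin{lemma}\label{lem:cross}
Let $U,V$ be disjoint relatively open subsets of $[b,c]\times[s,t]$, and suppose that each of their components meets the bottom side. Let $x_1<\dots<x_N$, with $(x_i,t)$ alternately in $U$ and $V$. Then there are $y_1<\dots<y_N$ such that $(y_i,s)$ lies in the same set as $(x_i,t)$.
\end{lemma}

\begin{proof}
Join $(x_i,t)$ to a point $(y_i,s)$ by a path inside its component. Consecutive paths are disjoint. Two disjoint paths in a rectangle cannot have interlaced endpoints on the boundary, so $y_i<y_{i+1}$.
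\end{proof}

\begin{lemma}\label{lem:order}
Let $u,v$ be solutions on $\RR\times[s,+\infty)$. Suppose that at each of $+\infty$ and $-\infty$, the ratios $u(x,s)/x$ and $v(x,s)/x$ converge to two different numbers. If $(u-v)(\cdot,s)$ is nondecreasing, nonincreasing, quasi-convex or quasi-concave, then so is $(u-v)(\cdot,t)$ for all $t>s$.
\end{lemma}

\begin{proof}
Fix $t$ and a level $c$. By \eqref{eq:B2}, $u-v-c$ has no zero on the lateral sides of $[-R,R]\times[s,t]$ when $R$ is large. So a component of $U=\{u-v>c\}$ or $V=\{u-v<c\}$ that meets a lateral side contains it. By Remark \ref{rem:component}, all components meet the bottom. The four properties say that, for every $c$, the function $u-v-c$ avoids the sign pattern $(+,-)$, $(-,+)$, $(-,+,-)$ or $(+,-,+)$ respectively. By Lemma \ref{lem:cross}, a pattern present at time $t$ is present at time $s$.
\end{proof}

\begin{notation}
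We write $u\preceq v$ if $(v-u)(\cdot,t)$ is nondecreasing for every $t$ at which both are defined.
\end{notation}

\subsection{Compactness Lemma}

\begin{lemma}\label{lem:compact}
Fix $M,R>0$. The solutions in $(-2R,2R)^2$ that are bounded by $M$, for all $\omega\in\Omega$ together, are equicontinuous on $[-R,R]^2$.
\end{lemma}

\begin{proof}
Since $\Omega$ is compact and invariant, it is enough to treat the following situation. The $u_n$ are solutions for $\omega_n\to\omega$, bounded by $M$ near $[-6r,6r]^2$, and $z_n,z_n'\to0$. Given $\delta>0$, we show that $\liminf|u_n(z_n)-u_n(z'_n)|\leq20\delta$. We pass to subsequences freely.

By Lemma \ref{lem:weak}(2) and Fatou's lemma, for any subsequence and a.e.\ $s\in(-3r,0)$,
\[
\liminf_{n}\int_{-3r}^{3r}\alpha(|\partial_xu_n(x,s)|)\,dx<\infty.
\]
Call such an $s$ \emph{good}. Along a further subsequence, the $u_n(\cdot,s)$ then have bounded total variation and converge uniformly on $[-3r,3r]$. We also use the barriers
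\[
\phi_{\rho,y,s}(z):=3M(x-y)^2/\rho^2+C_\rho(t-s).
\]
Here $C_\rho$ is so large that $\phi_{\rho,y,s}$ is a super-solution and $-\phi_{\rho,y,s}$ a sub-solution for $|x-y|\leq\rho$ and all $\omega$.

\medskip
STEP 1. \textbf{Claim:} for $y=\pm2r$ there are $\bar x\in(y-r,y+r)$ and a neighborhood of $(\bar x,0)$ on which, along a subsequence, each $u_n$ has oscillation at most $10\delta$.

Choose a good $s$ and $r'\in(0,r)$ such that $\phi:=\phi_{r,y,s}<\delta$ on $[y-r',y+r']\times[s,0]$. Let $C_*$ bound the total variation of the $u_n(\cdot,s)$. Divide $[y-r',y+r']$ into $N$ equal intervals. Suppose that for some $n$ and $t\in(s,0)$ the oscillation of $u_n(\cdot,t)$ exceeds $4\delta$ on all of them.

Each interval then contains a point where $u_n<(j-1)\delta$ and a point where $u_n>(j+2)\delta$, for some integer $j$. One value of $j$ serves for at least $N\delta/(2M)$ intervals. In $[y-r,y+r]\times[s,t]$ let
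\[
U:=\{u_n>(j+1)\delta+\phi\},\qquad V:=\{u_n<j\delta-\phi\}.
\]
These sets avoid the lateral sides, and they alternate along at least $N\delta/(2M)$ points of the top. Remark \ref{rem:component} and Lemma \ref{lem:cross} give $C_*\geq(N\delta/(2M)-1)\delta$. Fix $N$ so large that this is false.

Let $\rho:=r'/N$, and choose $t\in(s,0)$ with $C_\rho|t|<\delta$. For each $n$, $u_n(\cdot,t)$ has oscillation at most $4\delta$ on one of the intervals. Along a subsequence it is the same interval $[\bar x-\rho,\bar x+\rho]$. By comparison, $|u_n-u_n(\bar x,t)|\leq4\delta+\phi_{\rho,\bar x,t}$ on $[\bar x-\rho,\bar x+\rho]\times[t,r]$. The right side is less than $5\delta$ near $(\bar x,0)$, which proves the Claim.

\medskip
STEP 2. Let $\bar x_-<0<\bar x_+$ be the two points given by the Claim. Choose a good $s'$ so close to $0$ that the lateral sides of $Q:=[\bar x_-,\bar x_+]\times[s',-s']$ lie in the two neighborhoods. Along a subsequence, $u_n(\cdot,s')$ converges uniformly.

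Let $u^*$ and $u_*$ be the upper and lower relaxed limits of the $u_n|_Q$. They are a sub-solution and a super-solution for $\omega$ \cite[Section 6]{CIL}. They agree on the bottom of $Q$, by the barriers $\phi_{\rho,y,s'}$ with $\rho$ small. On the lateral sides, $u^*\leq u_*+20\delta$. By Lemma \ref{lem:CP}(1), $u^*(0)\leq u_*(0)+20\delta$.
\end{proof}

\begin{corollary}\label{cor:exist}
For every continuous $g=O(1+|x|)$ there is a solution on $\RR\times[s,+\infty)$ with $u(\cdot,s)=g$.
\end{corollary}

\begin{proof}
Solve with the data $g_n\in UC(\RR)$ that equal $g$ on $[-n,n]$ and are constant on each side. By \eqref{eq:B1} and Lemma \ref{lem:compact}, a subsequence converges locally uniformly for $t>s$ to a solution with linear growth. Given $x_0$ and $\eta>0$, there is $k$ with $|g_n(x)-g(x_0)|\leq\eta+k|x-x_0|$ for all $x$ and all large $n$. Lemma \ref{lem:barrier} with $f=g(x_0)\pm(\eta+\sqrt{\eta^2+k^2(x-x_0)^2})$ shows that the data are attained continuously.
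\end{proof}

We will not need uniqueness for such data.

\section{Space-time Correctors}\label{sec:corr}

\subsection{Slope and level of a corrector}

Let $\mathcal C:=\{w\in C(\RR^2):w(0)=0\}$, with locally uniform convergence. For a function $w$ on $\RR^2$ denote
\[
\tau_zw:=w(z+\cdot)-w(z),\qquad\|w\|:=\sup_{t\geq0,\,x\in\RR}\frac{|w(z)|}{1+|z|},\qquad w^{L}(z):=\inf_{z'}\{w(z')+L|z-z'|\}.
\]
For $0\leq m\leq\infty$, $\RR^2$ acts continuously on the Polish space $Y_m:=\Omega\times\mathcal C^m$. We write its points as $y=(\omega,w_1,w_2,\dots)$.

We use two standard facts about such actions. The first is Wiener's ergodic theorem: if $\QQ$ is ergodic and $f$ is bounded and measurable, then for a.e.\ $y$ and every rectangle $R$, the average of $f(\tau_zy)$ over $z\in TR$ tends to $\int f\,d\QQ$ as $T\to\infty$. The second is that every invariant probability measure is an average of ergodic ones.

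\begin{definition}
A \emph{corrector law} is an ergodic invariant probability measure on $Y_m$, with first marginal $\PP$, under which each coordinate $w=w_i$ satisfies the following.

(1) Almost surely, $w$ solves \eqref{eq:HJ} on $\RR^2$ and $\|w\|<\infty$.

(2) $\EE\max_{0\leq x\leq1}|w(x,0)|<\infty$.
\end{definition}

\begin{lemma}\label{lem:linear}
For each coordinate $w$ of a corrector law there are constants $q(w)$ and $\mu(w)$, called its slope and its level, such that almost surely
\begin{equation}\label{eq:linear}
w(z)=q(w)x-\mu(w)t+o(|z|).
\end{equation}
Moreover $q(w)=\EE\,w(1,0)$, and $\mu(w)=\EE[w^L(0,0)-w^L(0,1)]$ for every $L>|(q(w),\mu(w))|$.
\end{lemma}

\begin{proof}
By (2) and Birkhoff's theorem for $\tau_{(1,0)}$, $w(x,0)/x$ converges a.s.\ as $|x|\to\infty$ to a random variable $q$ with mean $\EE\,w(1,0)$. By (1) and invariance, $w$ has linear growth on every half-plane $t\geq s$. By \eqref{eq:B2}, $q$ is invariant under all shifts, so it is constant.

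Let $k:=|q|+1$ and $K:=k+\beta(k)$. For large $M$, the event $\{|w(x,0)|\leq M+k|x|\text{ for all }x\}$ has positive probability. Let $\mathcal G$ be the set of $z_*$ for which $\tau_{z_*}w$ is in this event. By \eqref{eq:B1},
\[
|w(z)-w(z_*)|\leq M+k+K|z-z_*|,\qquad z_*\in\mathcal G,\ t\geq t_*.
\]
By Wiener's theorem, for each rectangle $R$ the set $TR$ meets $\mathcal G$ for all large $T$. So every $z$ with $|z|\leq T$ is within $o(T)$ of a point $z_*\in\mathcal G$ with $t_*\leq t$. Applying this to the earlier of two points gives
\[
|w(z)-w(z')|\leq K|z-z'|+o(T),\qquad|z|,|z'|\leq T.
\]
Hence $w^{2K}$ is finite and $w-w^{2K}=o(|z|)$. The gradient of $w^{2K}$ is bounded and stationary. By Wiener's theorem and the Arzel\`a-Ascoli theorem, $T^{-1}w^{2K}(T\cdot)$ converges locally uniformly to a deterministic linear function. This proves \eqref{eq:linear}.

For $L>|(q,\mu)|$, the Lipschitz function $w^L$ also satisfies \eqref{eq:linear}. By stationarity and bounded convergence,
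\[
\EE[w^L(0,0)-w^L(0,1)]=\tfrac1n\EE[w^L(0,0)-w^L(0,n)]\to\mu.\qedhere
\]
\end{proof}

\subsection{Squeezing between two correctors}

\begin{lemma}\label{lem:squeeze}
Let $w_\pm\in C(\RR^2)$ satisfy $w_\pm=\ell_\pm+o(|z|)$, where $\ell_\pm=q_\pm x-\mu_\pm t$. Denote $k:=1+\max|q_\pm|$, $K:=2(2+k+\beta(k))$, and
\[
M(z):=\max_\pm\sup_{z'}\big\{|w_\pm(z')-w_\pm(z)-\ell_\pm(z'-z)|-|z'-z|\big\},\qquad D(z):=4M(z)+2k.
\]
Then $D$ is locally bounded and $D(z)=o(|z|)$. Every solution $u$ on a half-plane or on $\RR^2$ with $w_-\preceq u\preceq w_+$ satisfies
\begin{equation}\label{eq:squeeze}
|u(z')-u(z)|\leq D(z)+K|z'-z|.
\end{equation}
\end{lemma}

\begin{proof}
If $|w_\pm-\ell_\pm|\leq C_\delta+\delta|z|$ with $\delta\leq1$, then $0\leq M(z)\leq2C_\delta+2\delta|z|$. This gives the first assertion.

Let $s:=\min\{t,t'\}$. For each $\xi$, $u(\xi,s)-u(x,s)$ lies between the two numbers $w_\pm(\xi,s)-w_\pm(x,s)$. So
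\[
|u(\xi,s)-u(x,s)|\leq2M(z)+2|z'-z|+k|\xi-x|.
\]
Apply \eqref{eq:B1} at $z$ and at $z'$, and add the results.
\end{proof}

\begin{lemma}\label{lem:levels}
Let $w_\pm$, $v_n$, $v_n'$ be coordinates of one corrector law, with $w_-\preceq v_n\preceq v_n'\preceq w_+$ a.s. If $q(v_n')-q(v_n)\to0$, then $\mu(v_n')-\mu(v_n)\to0$.
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence. The function $f_n:=v_n'-v_n$ is nondecreasing in $x$, and for integers $j\geq1$,
\[
\EE[f_n(j,t)-f_n(-j,t)]=2j\,(q(v'_n)-q(v_n))\to0.
\]
So along a subsequence, almost surely, $f_n(x,t)-f_n(0,t)\to0$ for all $x$ and all rational $t$.

By \eqref{eq:squeeze}, $|v_n(z)|,|v_n'(z)|\leq D(0)+K|z|$. By Lemma \ref{lem:compact}, $(v_n,v_n')$ is precompact in $\mathcal C^2$. Any limit is a pair of solutions that vanish at $0$ and differ by a function of $t$. By Corollary \ref{cor:rigid} they are equal. Thus $f_n\to0$ locally uniformly, almost surely.

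The infima defining $v_n^{2K}$ and $(v'_n)^{2K}$ at $(0,0)$ and $(0,1)$ can be restricted to a random ball that does not depend on $n$. So $(v'_n)^{2K}-v_n^{2K}\to0$ at these two points. Now use the formula for $\mu$ in Lemma \ref{lem:linear} with $L=2K$, and bounded convergence.
\end{proof}

\subsection{Local limits}

Let $\QQ$ be a corrector law on $Y_m$. We call $y\in Y_m$ \emph{typical} if the following hold.

(T1) Each $w_i$ is a solution and satisfies \eqref{eq:linear}. Each relation $w_i\preceq w_j$ that holds a.s.\ holds at $y$.

(T2) For every rectangle $R$, with $Z$ uniform in $TR$, the law of $\tau_Zy$ converges weakly to $\QQ$ as $T\to\infty$.

(T3) For the function $D$ built from any two coordinates, every integer $L$ and every $R$, the probability that $D(Z)>L$ tends to $\QQ[D(0)>L]$.

By Wiener's theorem, $\QQ$-a.e.\ point is typical.

Fix a typical $y=(\omega,w_1,\dots)$, a number $s$ and a sequence $T_n\to\infty$. Let $u_n$ be solutions for $\omega$ on $\RR\times[sT_n,+\infty)$, extended to $\RR^2$ by their initial values. Let $R\subset\{t>s\}$ be a closed rectangle and let $Z_n$ be uniform in $T_nR$. Denote by $\nu_n$ the law of $(\tau_{Z_n}y,\tau_{Z_n}u_n)$ on $Y_m\times\mathcal C$, and by $v$ the last coordinate of this space.

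\begin{lemma}\label{lem:local}
Suppose that
\begin{equation}\label{eq:tight}
\lim_{L\to\infty}\limsup_{n\to\infty}\nu_n[\|v\|>L]=0.
\end{equation}
Then a subsequence of $\nu_n$ converges weakly to an invariant measure $\nu$. If moreover $\EE_\nu\max_{0\leq x\leq1}|v(x,0)|<\infty$, then almost every ergodic component of $\nu$ is a corrector law with marginal $\QQ$ on $Y_m$.
\end{lemma}

\begin{proof}
A fixed shift changes $\nu_n$ by $o(1)$ in total variation. Fix $r>0$. For large $n$, $v$ is $\nu_n$-a.s.\ a solution in $(-2r,2r)^2$. If $\|\tau_{(0,-2r)}v\|\leq L$, then $|v|\leq C(L,r)$ there, and Lemma \ref{lem:compact} gives a modulus of continuity on $[-r,r]^2$. So \eqref{eq:tight} and (T2) imply tightness.

A limit $\nu$ is invariant and has marginal $\QQ$. Solving the equation in a square is a closed condition, and so is $\|v\|\leq L$. Hence $\nu$-a.s.\ $v$ is a solution on $\RR^2$ with $\|v\|<\infty$. Almost every component inherits this, as well as the integrability. The marginals of the components are invariant and average to the ergodic measure $\QQ$, so almost all of them equal $\QQ$.
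\end{proof}

\section{Construction of the Effective Hamiltonian}\label{sec:chain}

\begin{definition}
A corrector law is a \emph{chain} if the slopes $q_i:=q(w_i)$ are distinct, and $w_i\preceq w_j$ a.s.\ whenever $q_i<q_j$. An \emph{extension} of a chain on $Y_m$, $m<\infty$, is a chain on $Y_{m+1}$ that has it as a marginal. The measure $\PP$ is a chain on $Y_0$.
\end{definition}

\subsection{Existence Lemma}

\begin{lemma}\label{lem:extend}
For every $b>0$, each finite chain has an extension with $q_{m+1}>b$, and an extension with $q_{m+1}<-b$.
\end{lemma}

\begin{proof}
We prove the first statement; the second is symmetric. We may assume that $b$ exceeds all slopes of the chain. Fix a typical $y$ and put $p:=b+2$. Let $w$ be the coordinate of largest slope. By Corollary \ref{cor:exist} there is a solution $u$ on $\RR\times[0,+\infty)$ with
\[
u(x,0)=w(x,0)+(p-q(w))x.
\]
By Lemma \ref{lem:order}, $w\preceq u$. If $m=0$, take $u(x,0)=px$. With $\beta:=\beta(p+1)$, \eqref{eq:B2} gives, for every $\delta\in(0,1)$,
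\begin{equation}\label{eq:nearlinear}
|u(z)-px|\leq C_\delta+\delta|x|+\beta t.
\end{equation}
Let $\theta:=1/(4\beta)$ and $R:=[0,1]\times[\theta,2\theta]$. Define $\nu_n$ as in Lemma \ref{lem:local}, with $T_n=n$ and $u_n=u$. By \eqref{eq:nearlinear} and Lemma \ref{lem:weak}(2), applied on a bounded number of squares,
\begin{equation}\label{eq:energy}
\int_{\theta n}^{2\theta n}\int_{-n}^{2n}\alpha(|u_x|)\,dx\,dt\leq Cn^2.
\end{equation}

For $z\in nR$ and large $L$, consider the inequality $|u(\xi,t)-u(x,t)|\leq L|\xi-x|$. It holds for $|\xi-x|\geq n$ by \eqref{eq:nearlinear}. By \eqref{eq:energy} and the Hardy-Littlewood maximal inequality in $x$, it holds for all $|\xi-x|\leq n$ unless $z$ lies in a fraction $C/L$ of $nR$. Together with \eqref{eq:B1}, this proves \eqref{eq:tight}. Let $\nu$ be a limit of the $\nu_n$.

By \eqref{eq:energy} and Jensen's inequality, $\EE_{\nu_n}\alpha(\max_{0\leq x\leq1}|v(x,0)|)\leq C$. So this maximum is uniformly integrable, and it is $\nu$-integrable. By \eqref{eq:nearlinear}, along the subsequence,
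\[
\EE_\nu v(1,0)=\lim_n\frac1{\theta n^2}\int_{\theta n}^{2\theta n}\int_0^1\big(u(n+h,t)-u(h,t)\big)\,dh\,dt\geq p-4\beta\theta=b+1.
\]
The order relation passes to the limit, so $w_i\preceq v$ holds $\nu$-a.s.\ for all $i$. By Lemmas \ref{lem:local} and \ref{lem:linear}, some ergodic component of $\nu$ is an extension with $q(v)>b$.
\end{proof}

\subsection{A maximal chain}

List as $J_1,J_2,\dots$ the open intervals with rational or infinite endpoints, and start from the chain $\PP$. At step $n$, suppose that the current chain has no slope in $J_n$ but has an extension with a slope in $J_n$. Then replace it by such an extension. Otherwise keep it.

By Lemma \ref{lem:extend}, the set $\mathcal S=\{q_1,q_2,\dots\}$ of all slopes obtained is unbounded above and below. By Kolmogorov's theorem, the chains obtained are the marginals of an invariant measure $\QQ$ on $Y_\infty$. It is ergodic, because functions of finitely many coordinates are dense in $L^2(\QQ)$ and their ergodic averages converge to constants. So $\QQ$ is a chain. We fix it from now on, and denote by $\mathcal E$ the closure of $\mathcal S$.

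\begin{definition}
Let $\oH(q_i):=\mu(w_i)$. By Lemma \ref{lem:levels}, this function is uniformly continuous on bounded subsets of $\mathcal S$. Extend it to $\mathcal E$ by continuity, and to each component of $\RR\setminus\mathcal E$ by linear interpolation. Then $\oH\in C(\RR)$.
\end{definition}

\begin{lemma}\label{lem:maximal}
Consider a corrector law on $Y_\infty\times\mathcal C$ with marginal $\QQ$ and last coordinate $v$. If $(v-w_i)(\cdot,0)$ is a.s.\ monotone for each $i$, then $q(v)\in\mathcal E$ and $\mu(v)=\oH(q(v))$.
\end{lemma}

\begin{proof}
Let $f:=(v-w_i)(\cdot,0)$. If $q(v)>q_i$, then $f$ is a.s.\ nondecreasing by \eqref{eq:linear}. By invariance and continuity, $w_i\preceq v$ a.s. In the same way, $v\preceq w_i$ if $q(v)<q_i$. If $q(v)=q_i$, then
\[
\frac1n\sum_{j=0}^{n-1}|f(j+1)-f(j)|=\frac{|f(n)|}n\to0.
\]
By Birkhoff's theorem $\EE|f(1)|=0$. So $f\equiv0$ a.s., and both relations hold.

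Suppose that $q(v)\notin\mathcal E$. Choose $J_n$ that contains $q(v)$ and does not meet $\mathcal S$. The joint law of $\omega$, the coordinates present before step $n$, and $v$ is an extension with a slope in $J_n$. So a slope in $J_n$ was added at step $n$, which is a contradiction.

Finally, choose slopes $q_{i_n}\to q(v)$ that are all $\leq q(v)$ or all $\geq q(v)$. By Lemma \ref{lem:levels}, $\mu(v)=\lim\oH(q_{i_n})=\oH(q(v))$.
\end{proof}

\section{Homogenization of Superlinear Hamiltonians}\label{sec:hom}

Fix a typical point $y=(\omega,w_1,w_2,\dots)$ of $\QQ$. The typical points contain a $\sigma$-compact set of full measure, so $\PP$-a.e.\ $\omega$ arises in this way. We prove convergence for this $\omega$.

\subsection{The effective equation almost everywhere}

\begin{lemma}\label{lem:ae}
Let $T_n\to\infty$, and let $u_n$ be solutions on $\RR\times[sT_n,+\infty)$ with $u_n(0,sT_n)=O(T_n)$. Assume the following.

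$(1)$ There are two coordinates $w_\pm$ of $y$ with $w_-\preceq u_n\preceq w_+$ for all large $n$.

$(2)$ For each $i$ and all large $n$, $(u_n-w_i)(\cdot,t)$ is quasi-convex for all $t$.

\noindent Then a subsequence of $T_n^{-1}u_n(T_n\cdot)$ converges locally uniformly on $\RR\times[s,+\infty)$ to a Lipschitz function $U$, and $U_t+\oH(U_x)=0$ a.e. The same holds with quasi-concave in place of quasi-convex.
\end{lemma}

\begin{proof}
Take $D$ and $K$ from Lemma \ref{lem:squeeze}. Let $\tilde u_n:=u_n^K$, with the infimum taken over the half-plane. It is $K$-Lipschitz, and $0\leq u_n-\tilde u_n\leq D=o(|z|)$. So along a subsequence the rescalings of $u_n$ and $\tilde u_n$ converge to the same $K$-Lipschitz function $U$.

\medskip
STEP 1: The local limit. Fix a rectangle $R=[b,c]\times[t_1,t_2]$ with $t_1>s$. By \eqref{eq:squeeze}, $\|\tau_zu_n\|\leq D(z)+K$. So (T3) gives \eqref{eq:tight}, and along a subsequence $\nu_n\to\nu$. Under $\nu$ we have $w_-\preceq v\preceq w_+$, which gives the integrability required in Lemma \ref{lem:local}.

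Fix $i$ and $r$. For large $n$ and each $t$, $(u_n-w_i)(\cdot,t)$ is monotone on $[x-r,x+r]$ for all $x$ outside an interval of length $2r$. Monotonicity on $[-r,r]$ is a closed condition. Hence $(v-w_i)(\cdot,0)$ is $\nu$-a.s.\ monotone on $\RR$. Apply Lemma \ref{lem:maximal} to the ergodic components of $\nu$. We obtain a random variable $\theta$ such that
\[
v(z)=\theta x-\oH(\theta)t+o(|z|)\qquad\nu\text{-a.s.}
\]
By \eqref{eq:squeeze}, $|(\theta,\oH(\theta))|\leq K$.

\medskip
STEP 2. \textbf{Claim:}
\begin{equation}\label{eq:mean}
\frac1{|R|}\int_R(U_x,U_t)\,dz=\EE_\nu\big(\theta,-\oH(\theta)\big).
\end{equation}
Let $e$ be a unit vector, $L>0$, and $\Delta_n:=(\tilde u_n(Z_n+Le)-\tilde u_n(Z_n))/L\in[-K,K]$. The gradients of the rescaled $\tilde u_n$ converge weakly to $\nabla U$, so $\EE\Delta_n\to|R|^{-1}\int_Re\cdot\nabla U$. Let $\pi$ be the projection of $\RR$ onto $[-K,K]$. Then
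\[
\Big|\Delta_n-\pi\Big(\frac{\tau_{Z_n}u_n(Le)}L\Big)\Big|\leq\min\Big\{2K,\frac{D(Z_n)+D(Z_n+Le)}L\Big\}.
\]
By (T3), the mean of the right side tends to $0$ when $n\to\infty$ and then $L\to\infty$. The mean of the term with $\pi$ tends first to $\EE_\nu\pi(v(Le)/L)$, and then to $\EE_\nu[e\cdot(\theta,-\oH(\theta))]$. This proves \eqref{eq:mean}.

\medskip
STEP 3. \textbf{Claim:}
\begin{equation}\label{eq:variation}
\EE_\nu|\theta-q|\leq\frac1{|R|}\int_R|U_x-q|\,dz\qquad\text{for all }q\in\mathcal E.
\end{equation}
By continuity we may take $q=q_i$. Let $f_n:=u_n-w_i$. By the triangle inequality, invariance and Fatou's lemma, $\EE_\nu|\theta-q_i|\leq\EE_\nu|(v-w_i)(1,0)|$. By weak convergence, this is at most
\[
\liminf_n\EE|f_n(Z_n+(1,0))-f_n(Z_n)|\leq\liminf_n\frac1{|R|}\int_{t_1}^{t_2}\frac{V_n(t)}{T_n}\,dt,
\]
where $V_n(t)$ is the total variation of $f_n(\cdot,T_nt)$ on $[bT_n,cT_n+1]$. The total variation of a continuous quasi-convex function on an interval is the sum of its end values minus twice its minimum. This formula, and quasi-convexity itself, pass to uniform limits. The quasi-concave case is the same. So $V_n(t)/T_n\to\int_b^c|U_x(x,t)-q_i|\,dx$ uniformly in $t$, and \eqref{eq:variation} follows.

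\medskip
STEP 4. Let $z_0$ be a Lebesgue point of $\nabla U$, and $p:=U_x(z_0)$. Take for $R$ squares centered at $z_0$ that shrink to it. Along a subsequence, the laws of $\theta$ converge to a probability measure $\lambda$ on $[-K,K]$. By \eqref{eq:mean} and \eqref{eq:variation},
\[
\int\theta\,d\lambda=p,\qquad\int\oH\,d\lambda=-U_t(z_0),\qquad\int|\theta-q|\,d\lambda\leq|p-q|\quad(q\in\mathcal E).
\]
Let $p_-:=\max(\mathcal E\cap(-\infty,p])$ and $p_+:=\min(\mathcal E\cap[p,+\infty))$. The choice $q=p_-$ gives $\int|\theta-p_-|\,d\lambda\leq\int(\theta-p_-)\,d\lambda$, so $\theta\geq p_-$ a.s. Likewise $\theta\leq p_+$ a.s. Since $\oH$ is affine on $[p_-,p_+]$, we conclude that $-U_t(z_0)=\oH(p)$.
\end{proof}

\subsection{Solutions with a corner}

\begin{lemma}\label{lem:wedge}
For each $p\in\RR$ and $\eta>0$ there is $\delta>0$ with the following property. Given $(x_0,s)\in\RR^2$, a sign $\varsigma=\pm1$ and $T_n\to\infty$, there are solutions $u_n$ on $\RR\times[sT_n,+\infty)$ such that a subsequence of $T_n^{-1}u_n(T_n\cdot)$ converges locally uniformly to a function $U$ with
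\[
\big|U(z)-p(x-x_0)-\varsigma\delta|x-x_0|+\oH(p)(t-s)\big|\leq\eta(t-s),\qquad t\geq s.
\]
\end{lemma}

\begin{proof}
Choose $\delta$ such that $|\oH-\oH(p)|\leq\eta$ on $[p-2\delta,p+2\delta]$, and such that $p\pm\delta$ and $p\pm2\delta$ are not in the countable set $\mathcal S$.

\medskip
STEP 1: Initial data. Let $h_{n,i}(x):=w_i(x,sT_n)-w_i(x_0T_n,sT_n)$. By \eqref{eq:linear}, $T_n^{-1}h_{n,i}(T_nx)\to q_i(x-x_0)$ locally uniformly. Choose $m_n\to\infty$ so slowly that this holds uniformly in $i\leq m_n$.

For $r$ between the smallest and the largest of $q_1,\dots,q_{m_n}$, define $g_{n,r}$ as follows: $g_{n,q_i}:=h_{n,i}$ for $i\leq m_n$, and $g_{n,r}$ is affine in $r$ between neighboring slopes. Then:
\begin{itemize}
\item $g_{n,r'}-g_{n,r}$ is nondecreasing for $r<r'$, and vanishes at $x_0T_n$;
\item $g_{n,r}(x)=rx+o(|x|)$ for fixed $n$;
\item $T_n^{-1}g_{n,r}(T_nx)\to r(x-x_0)$ locally uniformly for fixed $r$.
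\end{itemize}

STEP 2: Two auxiliary solutions. Let $r=p\pm2\delta$, and let $u_n^\pm$ be a solution with data $g_{n,r}$ at time $sT_n$ (Corollary \ref{cor:exist}). By Lemma \ref{lem:order}, for $i\leq m_n$ we have $w_i\preceq u_n^\pm$ if $q_i<r$, and $u_n^\pm\preceq w_i$ if $q_i>r$. So Lemma \ref{lem:ae} applies, and the limit $U^\pm$ satisfies
\[
\sup\big(\mathcal S\cap(-\infty,r)\big)\leq U^\pm_x\leq\inf\big(\mathcal S\cap(r,+\infty)\big).
\]
The function $\oH$ is affine between these two bounds. Thus $U^\pm$ is a Lipschitz solution of a linear transport equation with constant coefficients, with initial value $r(x-x_0)$. Hence $U^\pm_x\equiv p\pm2\delta$.

\medskip
STEP 3. Let $\varsigma=1$, and let $u_n$ be a solution with data $g_n:=\max\{g_{n,p-\delta},g_{n,p+\delta}\}$. This function equals $g_{n,p-\delta}$ to the left of $x_0T_n$ and $g_{n,p+\delta}$ to the right. So $g_n-g_{n,r}$ is nondecreasing for $r<p-\delta$, nonincreasing for $r>p+\delta$, and quasi-convex for every $r$.

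By Lemma \ref{lem:order}, $u_n^-\preceq u_n\preceq u_n^+$, and $(u_n-w_i)(\cdot,t)$ is quasi-convex for $i\leq m_n$. Lemma \ref{lem:ae} gives a limit $U$, and Step 2 gives $|U_x-p|\leq2\delta$. Therefore $|U_t+\oH(p)|\leq\eta$ a.e. Since $U(x,s)=p(x-x_0)+\delta|x-x_0|$, the estimate follows. For $\varsigma=-1$, use the minimum and quasi-concavity.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $g\in UC(\RR)$, and let $u^*$ and $u_*$ be the upper and lower relaxed limits of $u^\epsilon$ as $\epsilon\to0$. Both are within $m(t)$ of $g$. We show that $u^*$ is a sub-solution of \eqref{eq:eff}.

Let $\varphi$ be smooth, and let $u^*-\varphi$ have a local maximum at $z_0=(x_0,t_0)$ with $t_0>0$. Subtracting a constant, assume $u^*(z_0)=0$. Denote $(p,b):=\nabla\varphi(z_0)$. Choose $\epsilon_n\to0$ and $z_n\to z_0$ with $u^{\epsilon_n}(z_n)\to0$.

Fix $\eta>0$, take $\delta$ from Lemma \ref{lem:wedge}, and put $\Gamma:=2(|b|+|\oH(p)|+\eta)/\delta$. For small $r>0$ let
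\[
s:=t_0-r,\qquad Q:=[x_0-\Gamma r,x_0+\Gamma r]\times[s,s+2r].
\]
Take $u_n$ and $U$ from Lemma \ref{lem:wedge}, with $\varsigma=1$ and $T_n=1/\epsilon_n$. On $Q$ we have
\[
u^*\leq p(x-x_0)+b(t-s)-br+o(r).
\]
By the choice of $\Gamma$, $p(x-x_0)+b(t-s)\leq U$ on the bottom and the lateral sides of $Q$. Hence, along the subsequence, the maximum of $u^{\epsilon_n}-\epsilon_nu_n(\cdot/\epsilon_n)$ over these three sides has upper limit at most $-br+o(r)$. By Lemma \ref{lem:CP}(1), the same is true of the maximum over $Q$. Evaluating at $z_n$ gives
\[
0\leq U(z_0)-br+o(r)\leq\big(\eta-\oH(p)-b\big)r+o(r).
\]
Let $r\to0$ and then $\eta\to0$. We get $b+\oH(p)\leq0$, as required.

The same argument with $\varsigma=-1$ shows that $u_*$ is a super-solution. The comparison principle for \eqref{eq:eff}, which is the proof of Lemma \ref{lem:CP}(2) from \eqref{eq:init} on with $\kappa=0$, gives $u^*\leq u_*$. So $u^\epsilon$ converges locally uniformly to the solution of \eqref{eq:eff}.

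Finally, for $g=px$, comparison gives $px-t\sup_{z,\omega}H(p,z,\omega)\leq u^\epsilon\leq px-t\inf_{z,\omega}H(p,z,\omega)$. This proves \eqref{eq:Hbounds}.\qed

\section{Coercive Hamiltonians}

\subsection{Proof of Theorem \ref{thm:static}}

We may assume $H\geq1$. For integers $R\geq1$, let $\pi_R$ be the projection onto $[-R,R]$, and define
\[
H_R(p,x,\omega):=H(\pi_R(p),x,\omega)+(|p|-R)_+^2.
\]
By \textbf{(A3)}, the pair $(H_R,a)$ satisfies \textbf{(A1)-(A5)}. So it homogenizes to some $\oH_R$, on one event of full measure for all $R$.

\medskip
STEP 1: A Lipschitz bound. Let $g\in C^2(\RR)$ with $|g'|,|g''|\leq k$, and $\beta:=\beta(k)$. By \textbf{(A2$'$)}, there is $R_0\geq k+1$ such that $H>\beta+1$ for $|p|\geq R_0$. Let $R\geq R_0$, and let $u$ solve \eqref{eq:eps} with $H_R$ in place of $H$. By Lemma \ref{lem:barrier}, $|u-g|\leq\beta t$. Comparing $u$ with its time shifts gives $|u_t|\leq\beta$.

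We claim that $|u_x|\leq R_0$. Suppose that $u(x',t)-u(x,t)>R_0(x'-x)$ for some $x'>x$ and $t>0$. If $\theta$ and then $\kappa$ are small, the function
\[
u(\xi,s)-R_0(\xi-x)-\theta(\xi-x)^2-(s-t)^2/\kappa
\]
attains its maximum over $\{\xi\geq x,\ s\geq0\}$ at an interior point. There the test function has time derivative at least $-\beta$ and slope at least $R_0$. The equation gives $1\leq2\theta\Lambda^2$, which is false for small $\theta$. The lower bound on $u_x$ is symmetric.

\medskip
STEP 2: Smooth data. By Step 1, $u$ solves the original equation and does not depend on $R\geq R_0$. Taking $g=px$ with $|p|\leq k$, we see that $\oH_R(p)$ does not depend on $R\geq R_0$. Call this value $\oH(p)$. The function $\oH$ is continuous and satisfies \eqref{eq:Hbounds}. For $g$ as in Step 1, the limit of $u^\epsilon$ is $R_0$-Lipschitz in $x$ and solves the equation with $\oH_R$ for all large $R$. So it solves \eqref{eq:eff}.

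\medskip
STEP 3: General data. Lemmas \ref{lem:barrier} and \ref{lem:CP} do not use superlinearity. If one of the two functions in Lemma \ref{lem:CP}(2) is Lipschitz in $x$, its proof uses \eqref{eq:A5} only for bounded $p$, where it follows from \textbf{(A3)}. So the solutions of Step 1 can be compared with any solution of \eqref{eq:eps}.

Approximate $g\in UC(\RR)$ uniformly by functions $g_j$ as in Step 1. Their solutions $u_j^\epsilon$ converge uniformly to a solution with data $g$, and every solution with data $g$ is within $\sup|g-g_j|$ of $u_j^\epsilon$. The same estimate holds for \eqref{eq:eff}. This gives existence, uniqueness and homogenization.\qed

\subsection{Proof of Theorem \ref{thm:counter}}

Choose $L_0=1$ and $L_n\geq8^nL_{n-1}$ such that the numbers $1/L_n$, $n\geq1$, are linearly independent over the rationals. Let $v_n=1$ for odd $n$ and $v_n=2$ for even $n$. On $\Omega:=\prod_{n\geq1}\RR/L_n\ZZ$, with Haar measure, define
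\[
(\tau_z\omega)_n:=\omega_n+x-v_nt.
\]
No nontrivial character is invariant under the shifts in $x$, so the action is ergodic. Put
\[
\chi_n(z,\omega):=\big(1-2^{-n}\dist((\tau_z\omega)_n,0)\big)_+,\qquad c_0:=1,\qquad c_n:=(1-\chi_n)c_{n-1}+\chi_nv_n,
\]
and $c:=\limsup c_n$. These fields are stationary with values in $[1,2]$. Passing from $c_{n-1}$ to $c_n$ increases the Lipschitz constant by at most $3\cdot2^{-n}$, so $c$ is $3$-Lipschitz.

If $\chi_m(z,\omega)\neq0$ for some $|z|\leq4^mL_{m-1}$, then $\dist(\omega_m,0)\leq4^{m+1}L_{m-1}$. This has probability at most $8\cdot2^{-m}$. By the Borel-Cantelli lemma, almost surely, $c=c_n$ on the ball $|z|\leq4^{n+1}L_n$ for all large $n$.

In this ball $c=v_n$ on the lines $\omega_n+x-v_nt\in L_n\ZZ$. So these lines are trajectories of $\dot X=c(X,t,\omega)$, and every other trajectory stays between two consecutive lines. Let $X_0(z)$ be the position at time $0$ of the trajectory through $z$. Since $1\leq c\leq2$, it follows that
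\[
|X_0(z)-(x-v_nt)|\leq L_n\qquad\text{for }|z|\leq4^nL_n.
\]

For nondecreasing $g$, the function $g(\epsilon X_0(z/\epsilon))$ is nondecreasing in $x$ and is the viscosity solution of $u_t+c(z/\epsilon,\omega)u_x=0$. Hence it is the solution $u^\epsilon$ of \eqref{eq:eps}. For $\epsilon_n:=1/(2^nL_n)$ we obtain, locally uniformly,
\[
u^{\epsilon_n}(x,t)=g\big(x-v_nt+O(2^{-n})\big).
\]
The odd and the even indices give the two limits.\qed

\end{document}
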